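\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\numberwithin{equation}{section}

\DeclareMathOperator{\divergence}{div}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\bigO}{O}
\DeclareMathOperator{\smallo}{o}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Higher conformal eigenvalues in high dimensions]{Round metrics minimize higher eigenvalues of the conformal Laplacian in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the minimization of the $k$-th eigenvalue of the conformal Laplacian among conformal metrics of fixed volume. Let $N_\ell$ be the dimension of the space of spherical harmonics of degree at most $\ell$ on $\S^n$. We prove that, for large $n$ and all $\ell$ up to a fixed power of $n$, the round metrics are the only minimizers of the $N_\ell$-th eigenvalue in their conformal class. This gives the sharp constant and all the optimizers of the Cwikel--Lieb--Rozenblum inequality of rank $N_\ell$. We deduce that the existence theorems of Aubin ($k=1$) and of Ammann and Humbert ($k=2$) do not extend to all eigenvalues: in every large dimension, there is an open set of metrics with nowhere vanishing Weyl tensor for which the $N_2$-th conformal eigenvalue equals that of the round sphere and is not attained.
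\end{abstract}

\maketitle

\section{Introduction and main results}

Throughout this paper, $(M,g)$ is a closed Riemannian manifold of dimension $n\ge3$ with positive Yamabe invariant. Its conformal Laplacian
$$L_g:=\Delta_g+c_n\Scal_g,\quad\text{where }\Delta_g:=-\divergence_g\nabla\text{ and }c_n:=\frac{n-2}{4(n-1)},$$
has eigenvalues $0<\lambda_1(L_g)<\lambda_2(L_g)\le\dotsb$. Following Ammann and Humbert~\cite{AH}, the $k$-th conformal eigenvalue is
$$\Lambda_k(M,[g]):=\inf_{\hat g\in[g]}\lambda_k(L_{\hat g})\Vol(M,\hat g)^{\frac2n}.$$
Minimizers are sought among the generalized metrics $\beta g$, where $\beta\in L^{n/2}(M)$ is nonnegative and nonzero (see Section~\ref{Sec2}). We write $\Lambda_k(\S^n)$ for the conformal eigenvalues of the round sphere $(\S^n,g_0)$ and $\omega_n$ for its volume. Concentrating a metric at a point gives (see \cite{HPP1} and \cite[(1.7)]{HPP2})
\begin{equation}\label{Aubin}
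\Lambda_k(M,[g])\le\Lambda_k(\S^n).
\end{equation}

For $k=1$, this is the Yamabe problem. By the work of Aubin~\cite{A} and Schoen~\cite{Sc}, $\Lambda_1$ is always attained and \eqref{Aubin} is strict unless $(M,g)$ is conformally equivalent to the round sphere. For $k=2$, Ammann and Humbert~\cite{AH} showed that $\Lambda_2(\S^n)=2^{2/n}\Lambda_1(\S^n)$ is not attained, and that $\Lambda_2(M,[g])$ is attained if $n\ge11$ and $g$ is not locally conformally flat. Premoselli and V\'etois~\cite{PV} proved that this dimension is optimal: if $n\le10$, then no metric close to $g_0$ has a minimizer for $\Lambda_2$.

Much less is known when $k\ge3$. Humbert, P\'etrides and Premoselli~\cite{HPP1} proved that $\Lambda_k(M,[g])$ is attained when it lies below a threshold built from the lower conformal eigenvalues of $M$ and the numbers $\Lambda_j(\S^n)$. The existence theory on every manifold thus depends on the conformal spectrum of the sphere. For $n\ge7$, it is known that $n+2$ disjoint spheres are not optimal for $\Lambda_{n+2}(\S^n)$ (see \cite{AH,GGM}) and that $\Lambda_k(\S^n)$ is attained for some $3\le k\le n+1$ (see \cite{HPP1}). We are not aware of any index $k\ge3$ for which the value of $\Lambda_k(\S^n)$, or a minimizer, has been identified in these dimensions.

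\smallskip
On spherical harmonics of degree $\ell$, the operator $L_{g_0}$ has the eigenvalue $a_\ell$, and the largest index of this eigenvalue is $N_\ell$, where
$$a_\ell:=\Big(\frac n2+\ell\Big)\Big(\frac n2+\ell-1\Big)\quad\text{and}\quad N_\ell:=\binom{n+\ell}{n}+\binom{n+\ell-1}{n}.$$
In particular, $N_1=n+2$. Our first result is the following:

\begin{theorem}\label{Th1}
There exist absolute constants $\gamma>0$ and $n_0$ such that, if $n\ge n_0$ and $1\le\ell\le n^\gamma$, then
$$\Lambda_{N_\ell}(\S^n)=\Big(\frac n2+\ell\Big)\Big(\frac n2+\ell-1\Big)\,\omega_n^{\frac2n}.$$
A generalized metric attains $\Lambda_{N_\ell}(\S^n)$ if and only if it is a constant multiple of the pull-back of $g_0$ by a conformal diffeomorphism.
\end{theorem}

Some restrictions on $n$ and $\ell$ are necessary. If $n\le5$, then $n+2$ disjoint spheres do better than the round metric for $\ell=1$. For each fixed $n$, the conclusion fails when $\ell$ is large (see Section~\ref{Sec2}). We do not compute $\gamma$ and $n_0$, and the values which our proof would give are certainly far from optimal.

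\smallskip
In high dimensions, a nonzero Weyl tensor forces $\Lambda_1$ and $\Lambda_2$ to be attained, and it is natural to ask whether it does so for every $\Lambda_k$. Theorem~\ref{Th1} allows us to give a negative answer. We take $n_0$ so large that $n_0^\gamma\ge2$.

\begin{theorem}\label{Th2}
Assume that $n\ge n_0$. There exists a $C^3$-open set $\mathcal U$ of smooth metrics on $\S^n$ with nowhere vanishing Weyl tensor such that, for all $g\in\mathcal U$ and $2\le\ell\le n^\gamma$,
$$\Lambda_{N_\ell}(\S^n,[g])=\Lambda_{N_\ell}(\S^n)$$
and no generalized metric attains $\Lambda_{N_\ell}(\S^n,[g])$. Moreover, for each $h$ in a residual set of smooth symmetric $2$-tensors, $g_0+th\in\mathcal U$ for all sufficiently small $t\ne0$.
\end{theorem}

The nonexistence phenomenon found in \cite{PV} is therefore not confined to low dimensions, and equality in \eqref{Aubin} does not characterize the round sphere. The mechanism differs from that of \cite{PV}, which rests on the interaction of two bubbles. Here there is one bubble, whose optimal eigenvalue is multiple. The Weyl tensor splits this eigenvalue at first order, and no conformal change can undo the splitting.

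\smallskip
Higher conformal eigenvalues have been computed for a few other problems, such as the Laplacian on $\S^2$ by Karpukhin, Nadirashvili, Penskoi and Polterovich~\cite{KNPP} and the Dirac operator on $\S^2$ by Martynyuk~\cite{Ma}. In \cite{KNPP}, the optimum for the higher eigenvalues is only reached in the limit of several spheres. In Theorem~\ref{Th1}, one smooth metric is optimal for many indices at once.

\smallskip
In Section~\ref{Sec2}, we state a quantitative form of Theorem~\ref{Th1}, namely Theorem~\ref{Th3}, and we relate it to the Cwikel--Lieb--Rozenblum (CLR) inequality. Section~\ref{Sec3} contains a symmetrization argument and an analysis of the spectrum near the round metric, with constants independent of $n$ and $\ell$. The theorems are proved in Section~\ref{Sec4}.

\section{The conformal spectrum of the sphere and the CLR inequality}\label{Sec2}

We let $p:=n/2$. For a generalized metric $\beta g$, we let
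$$\lambda_k(g,\beta):=\inf_{\substack{E\subset H^1(M)\\\dim E=k}}\ \sup_{u\in E\setminus\{0\}}\frac{\int_MuL_gu\,dv_g}{\int_M\beta u^2\,dv_g}.$$
These numbers are the reciprocals of the positive eigenvalues of the compact operator $L_g^{-1/2}\beta L_g^{-1/2}$. They depend only on $\beta g$, and $\Lambda_k(M,[g])$ is the infimum of $\lambda_k(g,\beta)\|\beta\|_{L^p(M)}$ (see \cite{AH,HPP1}). On the sphere, integrals are taken with respect to the probability measure $\sigma:=\omega_n^{-1}dv_{g_0}$, and $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(\sigma)$. We let $\lambda_k(\beta):=\lambda_k(g_0,\beta)$,
$$\cB:=\Big\{\beta\ge0:\int\beta^p=1\Big\}\quad\text{and}\quad\cN_\beta(\lambda):=\#\{k:\lambda_k(\beta)\le\lambda\}.$$
If the form $\int uL_{g_0}u-\lambda\int\beta u^2$ is positive definite on a subspace of $H^1(\S^n)$ of codimension $\nu$, then $\cN_\beta(\lambda)\le\nu$.

For a conformal diffeomorphism $\Phi$ with $\Phi^*g_0=\varphi g_0$, we let $\beta^\Phi:=\varphi\cdot(\beta\circ\Phi)$. This action preserves $\cB$ and the eigenvalues, and it is unitary on $\beta^{p/2}\in L^2(\sigma)$. We measure the distance to the round metrics by
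$$\delta(\beta):=\inf_\Phi\big\|(\beta^\Phi)^{p/2}-1\big\|\in[0,\sqrt2).$$
The function $\delta$ is continuous on $\cB\subset L^p$. The infimum is attained, because $\int(\beta^\Phi)^{p/2}$ is positive and tends to $0$ when $\Phi$ leaves every compact set. Theorem~\ref{Th1} follows at once from part (i) of the next result.

\begin{theorem}\label{Th3}
There exist absolute constants $\gamma>0$ and $n_0$ such that, if $n\ge n_0$, $1\le\ell\le n^\gamma$ and $\beta\in\cB$, then
\begin{enumerate}
\item[(i)] $\lambda_{N_\ell}(\beta)\ge a_\ell+\frac\gamma4\,n\,\delta(\beta)^2$,\smallskip
\item[(ii)] $\cN_\beta(\lambda)<N_\ell\,(\lambda/a_\ell)^{n/2}$ for all $\lambda\in(0,a_\ell)$,\smallskip
\item[(iii)] $\lambda_{n+3}(\beta)\ge a_1+\frac\gamma2\,n$.
\end{enumerate}
\end{theorem}

In stereographic coordinates, $g_0=\varrho^2\xi$, where $\xi$ is the Euclidean metric and $\varrho(y):=2/(1+|y|^2)$. A nonzero potential $0\le V\in L^p(\R^n)$ can be written as $V=\lambda\varrho^2\beta$ with $\beta\in\cB$. Then $\int V^p\,dy=\lambda^p\omega_n$, and $\cN_\beta(\lambda)$ is the number $\cN(V)$ of negative eigenvalues and zero modes of $\Delta_\xi-V$. Hence (i) and (ii) give:

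\begin{corollary}\label{Cor}
If $n\ge n_0$ and $1\le\ell\le n^\gamma$, then every nonzero potential $0\le V\in L^{n/2}(\R^n)$ satisfies
$$\min\big(\cN(V),N_\ell\big)\le\frac{N_\ell}{a_\ell^{n/2}\,\omega_n}\int_{\R^n}V^{\frac n2}\,dy.$$
Equality holds if and only if $V(y)=4a_\ell\mu^2(\mu^2+|y-y_0|^2)^{-2}$ for some $\mu>0$ and $y_0\in\R^n$.
\end{corollary}

This is the finite-rank CLR inequality of Frank, Gontier and Lewin~\cite{FGL}, who found its best constant in rank two. They leave open whether $k\mapsto k\Lambda_k(\S^n)^{-n/2}$ is nondecreasing. Part (iii) shows that, for large $n$, it decreases from $k=n+2$ to $k=n+3$.

The potentials in Corollary~\ref{Cor} were introduced by Glaser, Grosse and Martin~\cite{GGM}. They conjectured that the best constant in the full CLR inequality, which is $\sup_kk\Lambda_k(\S^n)^{-n/2}=\lim_kk\Lambda_k(\S^n)^{-n/2}$ (see \cite{FGL}), equals $\max_\ell N_\ell a_\ell^{-n/2}\omega_n^{-1}$ (see also \cite{F}). This maximum exceeds the limit as $\ell\to\infty$, so Theorem~\ref{Th1} cannot hold for all $\ell$. Corollary~\ref{Cor} proves the finite-rank form of the conjecture for ranks up to $\exp(n^\gamma)$ along the sequence $N_\ell$. It does not prove the full conjecture, in which the optimal $\ell$ is of order $n^2$.

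\smallskip
The main obstacle to Theorem~\ref{Th3} is that $\lambda_k$ is not monotone under symmetrization when $k\ge2$. On the other hand, Morpurgo~\cite{Mo} proved by symmetrization that the round metric maximizes $\sum_k\lambda_k^{-m}$ for integers $m>n/2$. We take $m\approx\frac n4\ln(n/\ell)$, so that the harmonics of degree $\ell$ carry a share of order $\ell^{-1/2}$ of this sum. We then show that the sum loses a power of $n$ at a small fixed distance from the round metrics. Continuous symmetrization propagates this loss to all larger distances. Only a neighborhood of the round metrics remains, and there we prove the exact inequality by a second-order expansion.

The use of a continuous symmetrization to pass from a local to a global estimate is due to Christ~\cite{Ch}. Dolbeault, Esteban, Figalli, Frank and Loss~\cite{DEFFL} combined it with the competing symmetries of Carlen and Loss~\cite{CL} to find the dimensional dependence of the Bianchi--Egnell inequality~\cite{BE}. Their result corresponds to $\ell=0$, and it is the model for our argument. We also take from \cite{DEFFL} the idea of cutting the perturbation according to its size. There are two new difficulties. The eigenvalue $a_\ell$ splits into a large cluster, of which we must control almost every member. Moreover, a small perturbation of the weight can create additional eigenvalues below this cluster, and these have to be counted.

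\section{Symmetrization and spectral estimates}\label{Sec3}

From Lemma~\ref{Lem2} on, $n$ is larger than an absolute constant. The letter $C$ and the symbol $\bigO$ stand for absolute constants, and $\smallo(1)$ tends to $0$ as $n\to\infty$ uniformly in all other parameters. We let $\cH_j$ be the space of spherical harmonics of degree $j$, $P_j$ be the projection onto $\cH_j$ and $d_j:=\dim\cH_j$. Then $d_j\le\binom{n+j}j$ for all $j$, and
\begin{equation}\label{dims}
\frac{n^j}{j!}\le d_j\le N_j\le(1+\smallo(1))\frac{n^j}{j!}\quad\text{for }j\le n^{1/4}.
\end{equation}
The operator $D:=\frac1n\Delta_{g_0}$ acts on $\cH_j$ as $e_j:=(a_j-a_0)/n=j+j(j-1)/n$.

For $0<s<p$, we let $G_s$ be the integral operator on $\S^n$ with kernel proportional to $|x-x'|^{2s-n}$ and such that $G_s1=1$. By the Funk--Hecke formula, it acts on $\cH_j$ as
$$\kappa_{s,j}:=\prod_{i=0}^{j-1}\frac{p+i-s}{p+i+s}.$$
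For even integers $m>p/s$ and $\beta\in\cB$, we define
$$Z_{s,m}(\beta):=\tr\big(G_s^{1/2}\beta^sG_s^{1/2}\big)^m.$$
Since $G_1=a_0L_{g_0}^{-1}$, we have $Z_{1,m}(\beta)=\sum_k(a_0/\lambda_k(\beta))^m$. Part (i) of our first lemma is due to Morpurgo~\cite{Mo}.

\begin{lemma}\label{Lem1}
Let $\beta\in\cB$ and $Z:=Z_{s,m}$.
\begin{enumerate}
\item[(i)] $Z(\beta)\le Z(1)$.
\item[(ii)] If $0<\eps\le\delta(\beta)$, then there is $\beta'\in\cB$ with $\delta(\beta')=\eps$ and $Z(\beta')\ge Z(\beta)$.
\end{enumerate}
\end{lemma}

\proof[Proof of Lemma~\ref{Lem1}]
We identify $\beta$ with $V:=\varrho^2\beta\in L^p(\R^n)$. Up to a constant factor, $Z(\beta)^{1/(2m)}$ is the Schatten norm of order $2m$ of $V^{s/2}\Delta_\xi^{-s/2}$. Cwikel's theorem~\cite{Cw} states that $f\mapsto f\Delta_\xi^{-s/2}$ is bounded from $L^{n/s}$ to the weak Schatten class of order $n/s$. Since $n/s<2m$, the function $Z$ is finite and continuous on $\cB$. Moreover, up to a constant factor and with $y_{m+1}:=y_1$,
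\begin{equation}\label{loop}
Z(\beta)=\int_{(\R^n)^m}\prod_{i=1}^mV(y_i)^s\,|y_i-y_{i+1}|^{2s-n}\,dy_1\dotsm dy_m.
\end{equation}

Let $H$ be a half-space. For $y\in H$, write $y^+:=y$ and let $y^-$ be its mirror image. The polarization $V^H$ takes the larger of the two values $V(y^\pm)$ at $y^+$ and the smaller at $y^-$. We recall why it does not decrease \eqref{loop} (see \cite{BuS,Mo}). For $y,z\in H$ and signs $\iota,\iota'$, we can write $V(y^\iota)^s=f(y)+\iota f'(y)$ and $|y^\iota-z^{\iota'}|^{2s-n}=k(y,z)+\iota\iota'k'(y,z)$ with $f,k,k'\ge0$. After summation over the signs of $y_1,\dotsc,y_m$, the integrand is a polynomial with nonnegative coefficients in the numbers $f'(y_i)$. Polarization replaces $f'$ by $|f'|$.

We use two known facts. The symmetric decreasing rearrangement of a nonnegative function in $L^p(\R^n)$ is an $L^p$-limit of iterated polarizations \cite{BrS}. There is a rotation of $\S^n$ such that alternating it with this rearrangement, starting from any element of $\cB$, gives a sequence which converges in $L^p$ to $\beta=1$ (see \cite{CL} and \cite[Theorem~4.6]{LL}). Hence every nonempty closed subset of $\cB$ which is stable under rotations and polarizations contains $1$. Applied to $\{Z\ge Z(\beta)\}$, this gives (i).

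Assume that (ii) fails. Then $\delta>\eps$ on the set $\mathcal S:=\{Z\ge Z(\beta),\ \delta\ge\eps\}$, which is nonempty, closed and stable under rotations. Let $V\in\mathcal S$, $e$ be a unit vector and $H_t:=\{y\cdot e<t\}$. The path $t\mapsto V^{H_t}$ is continuous in $L^p$ and tends to $V$ as $t\to+\infty$. Indeed, this is clear for continuous functions with compact support, and polarizations are $L^p$-contractions. Along this path $Z\ge Z(\beta)$, so $\delta$ never equals $\eps$, and the path stays in $\mathcal S$. Thus $\mathcal S$ is stable under polarizations and contains $1$. This contradicts $\delta(1)=0$.
\endproof

We next estimate $Z_{s,m}(1)$ in high dimensions.

\begin{lemma}\label{Lem2}
Let $0<s\le p/2$ and let $m$ be an even integer such that $x:=n\kappa_{s,1}^m$ lies in $[\frac12,2n^{1/5}]$. Then $m>p/s$ and $Z_{s,m}(1)\le2e^x$. If moreover $x=i(1+\bigO(1/n))$ for an integer $1\le i\le n^{1/5}$, then
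\begin{equation}\label{share}
e^x\le C\sqrt i\,d_i\,\kappa_{s,i}^m.
\end{equation}
\end{lemma}

\proof[Proof of Lemma~\ref{Lem2}]
The number $\ln\frac{p+i+s}{p+i-s}=\int_{-s}^s\frac{du}{p+i+u}$ lies between $\frac p{p+2i}\left|\ln\kappa_{s,1}\right|$ and $\left|\ln\kappa_{s,1}\right|\le4s/p$. Hence $m\ge\frac p{4s}\ln(n/x)>p/s$ and
\begin{equation}\label{kappa}
\kappa_{s,1}^j\le\kappa_{s,j}\le\kappa_{s,1}^{\frac n4\ln(1+4j/n)}\le\kappa_{s,1}^{j-2j^2/n}.
\end{equation}
We split the sum $Z_{s,m}(1)=\sum_jd_j\kappa_{s,j}^m$ in three ranges. For $j\le n^{1/4}$, the $j$-th term is at most $(1+\smallo(1))x^j/j!$. For $n^{1/4}<j\le n/100$, it is at most $(3n^{3/4})^j(2n^{-4/5})^{0.98j}\le2^{-j}$. For $j>n/100$, we have $d_j\le(e(1+j/n))^n\le(1+4j/n)^{30n}$ and $\kappa_{s,j}^m\le(1+4j/n)^{-\frac n4\ln(n/x)}$. The last two ranges contribute $\smallo(1)$, and so $Z_{s,m}(1)\le2e^x$. Finally, $d_i\kappa_{s,i}^m\ge x^i/i!$ by \eqref{dims} and \eqref{kappa}, and Stirling's formula gives \eqref{share}.
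\endproof

These two lemmas improve the Sobolev inequality on subspaces of finite codimension.

\begin{lemma}\label{Lem3}
Let $0\le i\le n^{1/5}$ be an integer and let $W\ge0$ satisfy $\int(1+2W/p)^p\le2$. There is a subspace of $H^1(\S^n)$ of codimension at most $C\sqrt i\,d_i$ whose elements $u$ have the following properties:
\begin{enumerate}
\item[(i)] $\displaystyle\frac{a_i-n}{p^2}\int Wu^2\le\langle u,(D-e_i+1)u\rangle$.
\item[(ii)] If $E\ge1$ and $P_lu=0$ whenever $e_l>e_i+2E$, then
$$\int_{\{W\ge72E\}}W^3u^2\le C(1+E/p)^3\|u\|^2.$$
\end{enumerate}
\end{lemma}

\proof[Proof of Lemma~\ref{Lem3}]
We claim that, for $s=1$ and for some $s\in[p/4,p/2]$,
\begin{equation}\label{offcodim}
\int(1+2W/p)^su^2\le2^{s/p}\kappa_{s,i}\langle u,G_s^{-1}u\rangle
\end{equation}
provided $u$ satisfies at most $C\sqrt i\,d_i$ linear conditions. It suffices to show that, for $\beta\in\cB$, the operator $G_s^{1/2}\beta^sG_s^{1/2}$ has at most $C\sqrt i\,d_i$ eigenvalues greater than $\kappa_{s,i}$. If $i=0$, then there is none, as we see by letting $m\to\infty$ in Lemma~\ref{Lem1}~(i). If $i\ge1$, then there are at most $Z_{s,m}(1)\kappa_{s,i}^{-m}$ of them, and Lemma~\ref{Lem2} gives the claim once $x=i(1+\bigO(1/n))$. For $s=1$, such an $m$ exists since $\kappa_{1,1}=1+\bigO(1/n)$. When $s$ runs through $[p/4,p/2]$, $\kappa_{s,1}$ runs through $[1/3,3/5]$, so we can choose $s$ and $m$ with $x=i$.

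Since $2^{-1/p}a_i\ge a_i-n$, the case $s=1$ gives $(a_i-n)\int(1+2W/p)u^2\le\int uL_{g_0}u$, which is (i). For (ii), we use $s\in[p/4,p/2]$. If $q\ge0$ and $e_{i+q}\le e_i+2E$, then $q+q^2/n\le4E$, and
$$\frac{\kappa_{s,i}}{\kappa_{s,i+q}}\le\exp\sum_{l=0}^{q-1}\frac{2s}{p/2+l}\le\Big(1+\frac{3q}p\Big)^{2s}\le\Big(1+\frac{72E}p\Big)^s.$$
Thus the right-hand side of \eqref{offcodim} is at most $2(1+72E/p)^s\|u\|^2$. Where $W\ge72E$, Bernoulli's inequality gives
$$\Big(\frac{1+2W/p}{1+72E/p}\Big)^s\ge\Big(1+\frac W{p+72E}\Big)^{p/4}\ge\Big(\frac{pW}{12(p+72E)}\Big)^3,$$
and (ii) follows.
\endproof

We now turn to weights which are close to the round metrics. We fix $R:=100$ and $\eta:=1/100$, and we let $\eps_0\in(0,\eta)$ be an absolute constant, small enough for the estimates below. In the rest of this section, $\beta\in\cB$ and $\eps:=\delta(\beta)\in(0,\eps_0]$. After a conformal transformation, the infimum in the definition of $\delta(\beta)$ is attained at the identity. We then say that $\beta$ is \emph{centered}. The function $r:=\beta^{p/2}-1$ satisfies
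\begin{equation}\label{centered}
\|r\|=\eps,\quad\int r=-\frac{\eps^2}2\quad\text{and}\quad P_1r=0,
\end{equation}
where the last identity is obtained by differentiating along the conformal vector fields. We define
$$w:=\max\Big(\frac p2(\beta-1),-1\Big).$$
Since $\ln(1+r)\le\frac p2(\beta-1)\le2(\sqrt{1+r}-1)$, we have
\begin{equation}\label{wbounds}
w\le r,\quad|w|\le2|r|\quad\text{and}\quad w^2\le4|r|,
\end{equation}
and Taylor's formula gives
\begin{equation}\label{wtaylor}
w=r-\Big(\frac12-\frac1p\Big)r^2+\bigO(|r|^3)\quad\text{where }|r|\le\frac12.
\end{equation}
We let $0\le j\le n^{1/5}$ be an integer, $|t|\le1$, $\lambda:=a_j+nt$ and $\theta:=\lambda/p^2=1+\smallo(1)$. Since $\beta\le1+2w/p$,
\begin{equation}\label{form}
\frac1n\Big(\int uL_{g_0}u-\lambda\int\beta u^2\Big)\ge\langle u,(D-e_j-t)u\rangle-\theta\int wu^2.
\end{equation}

The last term is not a small perturbation of $D$ uniformly in $n$. Indeed, a concentrated part of $\beta$ with volume $\eps^2$ has $L^p$-norm $\eps^{2/p}$, which tends to $1$. The next lemma controls this term by the high frequencies alone, with coefficient exactly one.

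\begin{lemma}\label{Lem4}
Let $T:=\max(D-e_{j+R},0)$. There is a subspace of $H^1(\S^n)$ of codimension at most $\eps^2d_j/n$ on which
$$\theta\int wz^2\le\langle z,Tz\rangle+\eta\|z\|^2.$$
\end{lemma}

\proof[Proof of Lemma~\ref{Lem4}]
We let $c\in(0,1/72)$ be an absolute constant to be fixed below, and we define
$$K:=\min\Big(\frac12\left|\ln\eps\right|,\sqrt n\Big),\quad b:=cK\quad\text{and}\quad i:=\max(j-\lfloor b/4\rfloor,0).$$
Once $c$ is fixed, $b$ is as large as we wish if $\eps_0$ is small and $n$ is large. In particular,
\begin{equation}\label{shift}
e_{j+R}-e_i+2\le2(R+b/4)+2\le b.
\end{equation}
We let $\Omega:=\{w>\eta/4\}$ and $W:=(w+K\beta)\mathbf 1_\Omega$. On $\Omega$, we have $\beta\ge1$, $\beta^p\le Cr^2$ and $1+2W/p=(1+2K/p)\beta$. Hence $\int(1+2W/p)^p\le1+Ce^{2K}\eps^2\le2$, and Lemma~\ref{Lem3} applies. Let $\theta':=(a_i-n)/p^2\ge3/4$. By \eqref{shift}, $\theta-\theta'\le2b/p$. Since $w\le p\beta/2$ on $\Omega$, we get $\theta'W\ge\theta w+(\theta'K-b)\beta\ge\theta w+K/2$ on $\Omega$. Therefore
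\begin{equation}\label{first}
\int_\Omega\Big(\theta w+\frac K2\Big)u^2\le\langle u,(T+b)u\rangle
\end{equation}
for all $u$ in the subspace given by Lemma~\ref{Lem3}.

We write $z=u+y$, where $u:=T(T+b)^{-1}z$ and $y:=b(T+b)^{-1}z$. We let $E_k:=2^kb$ and split $y=\sum_{k\ge0}y_k$, where $y_0$ is the spectral component of $y$ on $\{T\le b\}$ and $y_k$, for $k\ge1$, is its component on $\{E_{k-1}<T\le E_k\}$. We require that $u$, and each $y_k$ with $E_k<\sqrt n$, belong to the subspace given by Lemma~\ref{Lem3}. If $i=0$, then this is no condition on $z$. If $i>0$, then $b\le Cn^{1/5}$, so $K<\sqrt n$ and $\eps^2=e^{-4b/c}$. In this case, \eqref{dims} gives $d_i\le n^{-b/8}d_j$, and the number of conditions is at most
$$C\sqrt i\,d_i\ln n\le n^{1-b/8}d_j\le n^{-1-b/16}d_j\le\eps^2d_j/n.$$

The conclusion of Lemma~\ref{Lem3}~(ii) now holds for every $y_k$ with $E=E_k$. This follows from \eqref{shift} if $E_k<\sqrt n$, and from Lemma~\ref{Lem3} with $i=0$ otherwise. Thus $\int W^3y_k^2\le CE_k^3\|y_k\|^2$ for all $k$. For $k=0$, since $W\ge K\ge72b$ on $\Omega$ and $b\le p$, we obtain the better bound $\|Wy_0\|^2\le C\|z\|^2$. Since $\sum_k\min(W^2/E_k^2,E_k/W)\le4$, the Cauchy--Schwarz inequality gives
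$$\Big\|W\sum_{k\ge1}y_k\Big\|^2\le4\sum_{k\ge1}\int\Big(E_k^2+\frac{W^3}{E_k}\Big)y_k^2\le C\sum_{k\ge1}E_k^2\|y_k\|^2\le Cb^2\|\mathbf 1_{T>b}\,z\|^2.$$
On $\Omega$, Young's inequality gives $\theta wz^2\le(\theta w+K/2)u^2+8K^{-1}W^2y^2$. Together with \eqref{first}, this yields
$$\theta\int_\Omega wz^2\le\Big\langle z,\frac{T^2}{T+b}z\Big\rangle+Ccb\,\|\mathbf 1_{T>b}\,z\|^2+\frac CK\|z\|^2,$$
where $C$ does not depend on $c$. We fix $c$ so that $Cc\le1/2$. Since $T-T^2/(T+b)\ge\frac b2\mathbf 1_{T>b}$, $C/K\le\eta/2$ and $\theta w\le\eta/2$ outside $\Omega$, the lemma follows.
\endproof

For $v\in\cH_j$, we define
$$Q(v):=-\theta\int wv^2-\frac{\theta^2}{1-3\eta}\sum_{i\ge1}\frac{\|P_{j+i}(wv)\|^2}{\min(i,R)}.$$
If $z$ is orthogonal to $\cH_0,\dotsc,\cH_j$, then completing the squares gives
\begin{equation}\label{square}
-\theta\int w(v^2+2vz)+(1-3\eta)\sum_{i\ge1}\min(i,R)\|P_{j+i}z\|^2\ge Q(v).
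\end{equation}
The form $Q$ may be indefinite, but it is positive on average:

\begin{lemma}\label{Lem5}
There are symmetric operators $X$ and $S$ on $\cH_j$ such that $Q\ge\eps^2/4+X-S$, $S\ge0$, $\tr X=0$ and
$$\tr X^2+\tr S\le Cn^{-1/2}\eps^2d_j.$$
\end{lemma}

\proof[Proof of Lemma~\ref{Lem5}]
Let $(Y_a)_a$ be an orthonormal basis of $\cH_j$. We first show that
\begin{equation}\label{product}
\sum_a\big\|P_{j+i}\big((f-P_if)Y_a\big)\big\|^2\le n^{-1/2}d_j\|f\|^2\quad\text{for }f\in L^2(\sigma),\ 0\le i\le R.
\end{equation}
The kernel of $P_k$ is $d_k\Gamma_k(x\cdot x')$, where $\Gamma_k$ is the Gegenbauer polynomial with $\Gamma_k(1)=1$. Write $\Gamma_j\Gamma_l=\sum_k\pi_{l,k}\Gamma_k$. The Funk--Hecke formula gives
$$\sum_a\|P_k(fY_a)\|^2=d_j\sum_l\pi_{l,k}\|P_lf\|^2.$$
The numbers $\pi_{l,k}$ are therefore nonnegative. Their sum over $k$ is $1$, and they vanish when $l>j+k$. The leading coefficient of $\Gamma_k$ is $\prod_{q<k}\frac{n-1+2q}{n-1+q}\in[1,e^{k^2/n}]$, so that $\pi_{l,j+l}\ge1-(j+l)^2/n$. Hence $\pi_{l,j+i}\le(3j+R)^2/n\le n^{-1/2}$ for all $l\ne i$, which proves \eqref{product}.

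For $1\le i<R$, we use
$$\|P_{j+i}(wv)\|^2\le(1+\eta)\|(P_iw)v\|^2+(1+\eta^{-1})\|P_{j+i}((w-P_iw)v)\|^2,$$
and we bound the sum over $i\ge R$ in the definition of $Q$ by $\|wv\|^2/R$. This gives $Q(v)\ge\int Fv^2-\langle v,Sv\rangle$, where
$$F:=-\theta w-\frac{11}{10}\Big(\sum_{i=1}^{R-1}\frac{(P_iw)^2}i+\frac{w^2}R\Big),\quad\langle v,Sv\rangle:=C\sum_{i=1}^{R-1}\|P_{j+i}((w-P_iw)v)\|^2.$$
We let $X:=P_j(F-\int F)P_j$. Since $\sum_aY_a^2$ is constant, $\tr X=0$. We recall from \cite{Du} that $\|Y\|_{L^4(\sigma)}\le3^{i/2}\|Y\|$ for $Y\in\cH_i$. With \eqref{wbounds}, this gives $\|F\|\le C\eps$, and the bounds on $\tr X^2$ and $\tr S$ follow from \eqref{product}.

It remains to show that $\int F\ge\eps^2/4$. The set $B:=\{|r|>\sqrt\eps\}$ has measure at most $\eps$. By duality, the $L^4$ bound gives $\|P_i(f\mathbf 1_B)\|\le C\eps^{1/4}\|f\|$ for $i<R$. Let $r_0:=r(1-\mathbf 1_B)$. By \eqref{wbounds} and \eqref{wtaylor}, both $P_iw$ and $P_ir$ are within $C\eps^{5/4}$ of $P_ir_0$ in $L^2$. Since $P_1r=0$,
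$$\sum_{i=1}^{R-1}\frac{\|P_iw\|^2}i\le\frac12\|r_0\|^2+C\eps^{9/4}.$$
On the other hand, \eqref{centered}, \eqref{wbounds} and \eqref{wtaylor} give
$$-\int w=\frac{\eps^2}2+\int(r-w)\ge\frac{\eps^2}2+\Big(\frac12-\frac1p\Big)\|r_0\|^2-C\eps^{5/2}.$$
Since $\|r_0\|\le\eps$ and $\|w\|\le2\eps$, we conclude that
$$\int F\ge\Big(\frac12-\frac1{20}-\frac{44}{1000}-C\eps^{1/4}-\smallo(1)\Big)\eps^2\ge\frac{\eps^2}4.$$
\endproof

We can now locate the eigenvalues of $\beta$.

\begin{lemma}\label{Lem6}
For $0<\eps=\delta(\beta)\le\eps_0$ and $0\le j\le n^{1/5}$, the following hold:
\begin{enumerate}
\item[(i)] $\cN_\beta(a_j+3n/4)\le N_j+\eps^2d_j/n$.\smallskip
\item[(ii)] $\cN_\beta(a_j+n\eps^2/8)\le C\eps^{-2}n^{-1/2}N_j$.\smallskip
\item[(iii)] $\cN_\beta(a_j+nt)\le(1-4\eps^2-4|t|)N_j$ for $-\eta\le t\le\eps^2/8$.
\end{enumerate}
\end{lemma}

\proof[Proof of Lemma~\ref{Lem6}]
Let $u=v+z$, where $v\in\cH_j$, and $z$ is orthogonal to $\cH_0,\dotsc,\cH_j$ and lies in the subspace given by Lemma~\ref{Lem4}. Since $D-e_j-T\ge\min(i,R)$ on $\cH_{j+i}$, the right-hand side of \eqref{form} is at least
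\begin{equation}\label{lower}
-t\|v\|^2-\theta\int w(v^2+2vz)+\sum_{i\ge1}\big(\min(i,R)-t-\eta\big)\|P_{j+i}z\|^2.
\end{equation}
Taking $v=0$ and $t=3/4$ gives (i).

Now let $-\eta\le t\le\eps^2/8$ and $\tau:=\eps^2/4-t\in[\eps^2/8,1]$. By \eqref{square} and Lemma~\ref{Lem5}, \eqref{lower} is at least $\langle v,(\tau+X-S)v\rangle+\eta\|z\|^2$. Let $\Pi$ be the projection onto the positive spectral subspace of $\tau+X-S$, and let $\vartheta d_j$ be its rank. Then
\begin{equation}\label{count}
\cN_\beta(a_j+nt)\le N_j-\vartheta d_j+\eps^2d_j/n.
\end{equation}
Since $\tr((\tau+X-S)(1-\Pi))\le0$ and $\tr X=0$, we have $\tau(1-\vartheta)d_j\le\tr S+\tr(X(\Pi-\vartheta))$. Writing $\zeta:=Cn^{-1/2}\eps^2$, we obtain
\begin{equation}\label{cheb}
\tau(1-\vartheta)\le\zeta+\sqrt{\zeta\vartheta(1-\vartheta)}.
\end{equation}
This implies $1-\vartheta\le3\zeta/\tau^2$. Since $N_j-d_j\le2jN_j/n$ by \eqref{dims}, (ii) follows from \eqref{count}.

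For (iii), it suffices by \eqref{count} to check that $\vartheta\ge8(\eps^2+|t|)$. This is clear if $\vartheta>1/2$. Otherwise, \eqref{cheb} and $\zeta\le\tau/4$ give $\vartheta\ge\tau^2/(16\zeta)$. Since $\tau^2\ge\eps^2(\eps^2+|t|)/72$, the required bound holds for large $n$.
\endproof

\section{Proofs of Theorems~\ref{Th1}, \ref{Th2} and \ref{Th3}}\label{Sec4}

\proof[Proof of Theorems~\ref{Th1} and \ref{Th3}]
We let $\gamma:=\eps_0^2/20$, $1\le\ell\le n^\gamma$ and $J:=\lfloor n^{1/5}\rfloor$. We choose even integers $m>m'$ such that
$$x:=n\kappa_{1,1}^m=\ell(1+\bigO(1/n))\quad\text{and}\quad n\kappa_{1,1}^{m'}=2\ell(1+\bigO(1/n)).$$
Then $m=(1+\smallo(1))\frac n4\ln(n/\ell)$, and so
\begin{equation}\label{weight}
(1+nt/a_j)^m=(n/\ell)^{(1+\smallo(1))t}\quad\text{for }j\le J\text{ and }|t|\le1.
\end{equation}

We claim that
\begin{equation}\label{loss}
Z_{1,m}(\beta)\le Cn^{-2\gamma}e^x\quad\text{if }\delta(\beta)\ge\eps_0.
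\end{equation}
By Lemma~\ref{Lem1}~(ii), we may assume that $\delta(\beta)=\eps_0$. By the sharp Sobolev inequality, $\lambda_1(\beta)\ge a_0$. The intervals $[a_j-n/3,a_j+3n/4]$, $0\le j\le J$, cover $[a_0,a_J]$. By Lemma~\ref{Lem6}, the $j$-th interval contains at most $2N_j$ eigenvalues, and all but $Cn^{-1/2}N_j$ of them are greater than $a_j+n\eps_0^2/8$. By \eqref{weight}, its contribution to $Z_{1,m}(\beta)$ is at most
$$\big(2n^{-\eps_0^2/10}+Cn^{-1/2}n^{2/5}\big)N_j(a_0/a_j)^m\le Cn^{-2\gamma}d_j\kappa_{1,j}^m.$$
By Lemma~\ref{Lem2}, the sum of these contributions is at most $Cn^{-2\gamma}e^x$. By \eqref{kappa} and Lemmas~\ref{Lem1} and \ref{Lem2}, the eigenvalues greater than $a_J$ contribute at most
$$\kappa_{1,J}^{m-m'}Z_{1,m'}(1)\le2\,(2/3)^Je^{3\ell}\le1/n.$$
This proves \eqref{loss}.

Since $\cN_\beta(\lambda)(a_0/\lambda)^m\le Z_{1,m}(\beta)$, Lemmas~\ref{Lem1} and \ref{Lem2} and \eqref{loss} give, for all $\lambda>0$,
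\begin{align}
\cN_\beta(\lambda)&\le C\sqrt\ell\,N_\ell\,(\lambda/a_\ell)^m&&\text{for all }\beta\in\cB,\label{all}\\
\cN_\beta(\lambda)&\le n^{-\gamma}N_\ell\,(\lambda/a_\ell)^m&&\text{if }\delta(\beta)\ge\eps_0.\label{far}
\end{align}

Assume first that $\delta(\beta)\ge\eps_0$. Since $m>p$, \eqref{far} gives (ii). Applied to $\lambda=\lambda_{N_\ell}(\beta)$, it also gives
$$\lambda_{N_\ell}(\beta)\ge a_\ell\Big(1+\frac{\gamma\ln n}m\Big)\ge a_\ell+\frac{\gamma n}2.$$
This implies (i), since $\delta(\beta)^2\le2$, and its case $\ell=1$ implies (iii).

Assume next that $\delta(\beta)<\eps_0$. If $\delta(\beta)=0$, then (i) and (iii) are clear. Otherwise, (i) follows from Lemma~\ref{Lem6}~(iii) with $t=\eps^2/8$, and (iii) follows from Lemma~\ref{Lem6}~(i) with $j=1$, because $\eps^2d_1/n<1$. To prove (ii), write $\lambda=a_\ell+nt$ with $t<0$. If $t\le-\eta$, then $C\sqrt\ell\,(\lambda/a_\ell)^{m-p}\le Cn^{(\gamma-\eta)/2}<1$ by \eqref{weight}, and we use \eqref{all}. If $t>-\eta$, then
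$$\cN_\beta(\lambda)\le(1-4|t|)N_\ell<(1-2|t|)N_\ell\le N_\ell\,(\lambda/a_\ell)^p.$$
Here the first inequality is Lemma~\ref{Lem6}~(iii) if $\delta(\beta)>0$, and it follows from $\cN_\beta(\lambda)=N_{\ell-1}$ if $\delta(\beta)=0$. The last one is Bernoulli's inequality. This proves Theorem~\ref{Th3}, and hence Theorem~\ref{Th1}.
\endproof

In the rest of the paper, we fix $n\ge n_0$ and $2\le\ell\le n^\gamma$, and constants may depend on them. We may assume that $n_0>16$. We let $(Y_a)_a$ be an orthonormal basis of $\cH_\ell$ and define
$$\cT:=\Big\{\Theta_A:=\sum_{a,b}A_{ab}\,dY_a\otimes dY_b\ :\ A\text{ symmetric and }\sum_{a,b}A_{ab}Y_aY_b=0\Big\}.$$
Quadratic relations of this kind go back to do Carmo and Wallach~\cite{dCW}. The space $\cT$ is invariant under isometries. Applying $\Delta_{g_0}$ to the relation shows that $\Theta_A$ is trace-free. Its divergence is a combination of $d\tr\Theta_A$ and $d\sum A_{ab}Y_aY_b$, and so it vanishes. In stereographic coordinates, $\varrho^{n-2}\Theta_A$ is therefore trace-free and divergence-free with respect to $\xi$, and it is $\bigO(|y|^{-2n})$ at infinity. The next lemma shows that $\cT$ detects the Weyl tensor. Repeated indices are summed.

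\begin{lemma}\label{Lem7}
Let $\cW$ be an algebraic Weyl tensor on $\R^n$ such that
$$\int_{\R^n}\cW_{acbd}\,y_cy_d\,\Theta_{ab}\,\varrho^{n-2}\,dy=0\quad\text{for all }\Theta\in\cT.$$
Then $\cW=0$. In particular, $\dim\cT>n+1$.
\end{lemma}

\proof[Proof of Lemma~\ref{Lem7}]
The tensors $\cW$ with this property form an $O(n)$-invariant subspace of an irreducible representation. It suffices to show that this subspace is proper, and we may complexify. Let $z_1:=x_1+\mathrm ix_2$, $z_2:=x_3+\mathrm ix_4$ and $f:=\operatorname{Re}\,(x_5+\mathrm ix_6)^{\ell-2}$. The functions $fz_1z_2$, $fz_1^2$ and $fz_2^2$ are spherical harmonics of degree $\ell$. The relation $(fz_1z_2)^2-(fz_1^2)(fz_2^2)=0$ gives the tensor
$$\Theta=f^2(z_1dz_2-z_2dz_1)^2=f^2\varrho^4\,\alpha\otimes\alpha,$$
where $\alpha:=\zeta_1d\zeta_2-\zeta_2d\zeta_1$, $\zeta_1:=y_1+\mathrm iy_2$ and $\zeta_2:=y_3+\mathrm iy_4$. The $2$-form $\psi:=d\bar\zeta_1\wedge d\bar\zeta_2$ is decomposable and its factors span an isotropic plane, so $\cW:=\psi\otimes\psi$ is a Weyl tensor. It satisfies $\cW_{acbd}y_cy_d=\bar\alpha_a\bar\alpha_b$. For this pair, the integral equals $\int f^2\varrho^{n+2}|\alpha|^4dy>0$.
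\endproof

For a symmetric $2$-tensor $h$ and a conformal diffeomorphism $\Phi$ with $\Phi^*g_0=\varphi g_0$, we let $h^\Phi:=\varphi^{-1}\Phi^*h$. Then $\lambda_k(g^\Phi,\beta^\Phi)=\lambda_k(g,\beta)$ for every metric $g$. We consider sequences of smooth metrics such that, as $k\to\infty$,
\begin{equation}\label{close}
dv_{g_k}=dv_{g_0},\quad\|g_k-g_0\|_{L^\infty}\to0\quad\text{and}\quad\sup_{u\ne0}\bigg|\frac{\int uL_{g_k}u}{\int uL_{g_0}u}-1\bigg|\to0.
\end{equation}
By conformal covariance, \eqref{close} is preserved when $g_k$ is replaced by $g_k^{\Phi_k}$, for any sequence $(\Phi_k)_k$.

\begin{lemma}\label{Lem8}
Let $g_k=g_0+\tau_kh_k$ satisfy \eqref{close}, where $0\ne\tau_k\to0$ and $h_k\rightharpoonup h$ weakly in $W^{2,4}(\S^n)$. Assume that there are $\beta_k\in\cB$ such that $\beta_k\to1$ in $L^p$ and $\lambda_{N_\ell}(g_k,\beta_k)\le a_\ell$. Then $h$ is $L^2$-orthogonal to $\cT$.
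\end{lemma}

\proof[Proof of Lemma~\ref{Lem8}]
Since $\beta_k\to1$, we can center $\beta_k$ by conformal maps which, along a subsequence, tend to the identity. This does not change $h$. We may thus assume that $\beta_k$ is centered and $\eps_k:=\delta(\beta_k)\to0$. We let $w_k$ and $Q_k$ be as in Section~\ref{Sec3}, with $j=\ell$ and $t=0$. They vanish if $\eps_k=0$. We let $B_k$ be the bilinear form of $\frac1n(L_{g_k}-L_{g_0})$.

Since $dv_{g_k}=dv_{g_0}$, we have $\tr h_k=\bigO(|\tau_k||h_k|^2)$. Moreover,
\begin{align*}
\Scal_{g_k}-\Scal_{g_0}&=\tau_k\big(\divergence\divergence h_k+\Delta_{g_0}\tr h_k-(n-1)\tr h_k\big)\\
&\quad+\bigO\big(\tau_k^2(|h_k|^2+|\nabla h_k|^2+|h_k||\nabla^2h_k|)\big).
\end{align*}
This function is $\bigO(|\tau_k|)$ in $L^2$, and its integral is $\bigO(\tau_k^2)$. Hence $|B_k(v,u)|\le C|\tau_k|\|v\|\|u\|_{H^1}$ for $v\in\cH_\ell$. Since $\sum_aY_a^2$ is constant and $\sum_adY_a\otimes dY_a$ is a constant multiple of $g_0$, we also obtain, for every $\Theta_A\in\cT$,
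\begin{equation}\label{traces}
\sum_aB_k(Y_a,Y_a)=\bigO(\tau_k^2),\quad\sum_{a,b}A_{ab}B_k(Y_a,Y_b)=-\frac{\tau_k}n\langle h_k,\Theta_A\rangle+\bigO(\tau_k^2).
\end{equation}

Let $u=v+z$, where $v\in\cH_\ell$ and $z$ is orthogonal to $\cH_0,\dotsc,\cH_\ell$. By \eqref{form} and \eqref{square},
$$\frac1n\Big(\int uL_{g_k}u-a_\ell\int\beta_ku^2\Big)\ge Q_k(v)+3\eta\langle z,(D-e_\ell)z\rangle-\theta\int w_kz^2+B_k(u,u).$$
Since $w_k\to0$ in $L^p$ and \eqref{close} holds, $\int w_kz^2$ and $B_k(z,z)$ are $\smallo(\|z\|_{H^1}^2)$ as $k\to\infty$. The right-hand side is thus at least $M_k(v)+\eta\|z\|^2$, where
$$M_k(v):=Q_k(v)+B_k(v,v)-C\tau_k^2\|v\|^2.$$
If $M_k(v)>0$ for some $v$, then the left-hand side is positive definite on a subspace of codimension $N_\ell-1$, which contradicts $\lambda_{N_\ell}(g_k,\beta_k)\le a_\ell$. Hence $M_k\le0$. By Lemma~\ref{Lem5} and \eqref{traces}, $\tr M_k\ge\eps_k^2d_\ell/8-C\tau_k^2$. It follows that $\eps_k=\bigO(|\tau_k|)$ and that all the entries of $M_k$ are $\bigO(\tau_k^2)$.

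We now contract $M_k$ with $A$. The term of $Q_k$ which is linear in $w_k$ drops out, because $\sum A_{ab}Y_aY_b=0$. The other term is $\bigO(\eps_k^2)$. By \eqref{traces}, we obtain $\langle h_k,\Theta_A\rangle=\bigO(|\tau_k|)$, and the lemma follows.
\endproof

\proof[Proof of Theorem~\ref{Th2}]
There are finitely many values of $\ell$, so it suffices to treat one of them. We consider the smooth symmetric $2$-tensors $h$ such that
\begin{enumerate}
\item[(a)] for every conformal diffeomorphism $\Phi$, $h^\Phi$ is not orthogonal to $\cT$,
\item[(b)] the linearization at $g_0$ of the Weyl tensor in the direction $h$ vanishes nowhere.
\end{enumerate}
These tensors form a residual set. Indeed, in (a) it suffices to let $\Phi$ run through the $(n+1)$-dimensional family of conformal dilations. For each $\Phi$, the linear map $h\mapsto\langle h^\Phi,\cdot\rangle$ is onto $\cT^*$, and $\dim\cT>n+1$. In (b), the linearized Weyl tensor at a given point is onto a space of dimension greater than $n$. By parametric transversality, each condition is open and dense when the parameter is restricted to a compact set.

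We let $h$ satisfy (a) and (b), and we let $g_k=g_0+t_kh_k$ be smooth metrics with $0\ne t_k\to0$ and $h_k\to h$ in $C^3$. For large $k$, the Weyl tensor of $g_k$ vanishes nowhere. We claim that, for large $k$, every generalized metric $\beta g_k$ of volume $\omega_n$ satisfies $\lambda_{N_\ell}(g_k,\beta)>a_\ell$. In view of Theorem~\ref{Th1} and \eqref{Aubin}, the theorem follows by taking for $\mathcal U$ the $C^3$-interior of the set of metrics with these two properties.

After a conformal change, we may assume that $dv_{g_k}=dv_{g_0}$. This replaces $h$ by its trace-free part and does not affect (a) and (b). Then \eqref{close} holds. If the claim fails, then along a subsequence there are $\beta_k\in\cB$ with $\lambda_{N_\ell}(g_k,\beta_k)\le a_\ell$. By \eqref{close}, $\lambda_{N_\ell}(\beta_k)\le a_\ell+\smallo(1)$. By Theorem~\ref{Th3}~(i), there are conformal diffeomorphisms $\Phi_k$ such that
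\begin{equation}\label{conv}
\beta_k^{\Phi_k}\to1\quad\text{in }L^p.
\end{equation}
If a subsequence of $(\Phi_k)_k$ converges to some $\Phi$, then Lemma~\ref{Lem8}, applied to $g_k^{\Phi_k}$ with $\tau_k=t_k$, shows that $h^\Phi$ is orthogonal to $\cT$. This contradicts (a).

Otherwise, after composing with isometries and passing to a subsequence, we may assume that $\Phi_k(y)=\mu_ky$ in fixed stereographic coordinates, where $\mu_k\to0$. We write $g_k=\varrho^2(\xi+t_kH_k)$. We first arrange that
\begin{equation}\label{gauge}
H_k(0)=0\quad\text{and}\quad\partial H_k(0)=0.
\end{equation}
Let $\chi$ be a cutoff function equal to $1$ near $0$. The $2$-jets of normal coordinates give a convergent sequence of polynomial vector fields $X_k$ of degree at most $2$, with $X_k(0)=0$, such that $\Psi_k:=\mathrm{Id}+t_k\chi X_k$ satisfies $\Psi_k^*(\xi+t_kH_k)=\xi+\bigO(|y|^2)$. We pull back $g_k$ and $\beta_kg_k$ by $\Psi_k$, and we restore the condition $dv_{g_k}=dv_{g_0}$ by a conformal change. Then \eqref{gauge} holds. The limit $h$ changes by a Lie derivative of $g_0$ and a pure trace term, so it still satisfies (b). The measure $(\beta_k^{\Phi_k})^p\sigma$ is pulled back by $\Phi_k^{-1}\Psi_k\Phi_k$, which tends to the identity in $C^1_{\rm loc}(\R^n)$. Its Jacobian tends to $1$ in $L^1(\sigma)$ by Scheff\'e's lemma, so \eqref{conv} still holds.

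We now have
$$g_k^{\Phi_k}=g_0+\tau_k\tilde h_k,\quad\text{where }\tau_k:=t_k\mu_k^2\text{ and }\tilde h_k(y):=\varrho(y)^2\mu_k^{-2}H_k(\mu_ky).$$
Since $(h_k)_k$ is bounded in $C^2(\S^n)$, \eqref{gauge} gives $|\partial^iH_k(y)|\le C|y|^{2-i}$ on $\R^n$ for $i\le2$. Hence $|\nabla^i\tilde h_k|_{g_0}\le C(1+|y|)^{2+i}$. Since $n>16$, the sequence $(\tilde h_k)_k$ is bounded in $W^{2,4}(\S^n)$. It converges pointwise to $\varrho^2H$, where $H$ is the quadratic Taylor polynomial of $\varrho^{-2}h$ at $0$. Lemma~\ref{Lem8} gives
\begin{equation}\label{orth}
\int_{\R^n}H_{ab}\,\Theta_{ab}\,\varrho^{n-2}\,dy=0\quad\text{for all }\Theta\in\cT.
\end{equation}
Let $\cW$ be the linearized Weyl tensor of $H$, which is nonzero by (b). The linearized form of the expansion of a metric in conformal normal coordinates (see \cite{LP}) states that $H_{ab}+\frac13\cW_{acbd}y_cy_d$ is the sum of a pure trace term and the Lie derivative of $\xi$ along a cubic vector field. These two terms do not contribute to \eqref{orth}, since $\varrho^{n-2}\Theta$ is trace-free, divergence-free and $\bigO(|y|^{-2n})$. Lemma~\ref{Lem7} then gives $\cW=0$. This contradiction proves the claim, and with it Theorem~\ref{Th2}.
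\endproof

\begin{thebibliography}{99}

\bibitem{AH} B. Ammann and E. Humbert, \emph{The second Yamabe invariant}, J. Funct. Anal. \textbf{235} (2006).

\bibitem{A} T. Aubin, \emph{\'Equations diff\'erentielles non lin\'eaires et probl\`eme de Yamabe concernant la courbure scalaire}, J. Math. Pures Appl. \textbf{55} (1976).

\bibitem{BE} G. Bianchi and H. Egnell, \emph{A note on the Sobolev inequality}, J. Funct. Anal. \textbf{100} (1991).

\bibitem{BrS} F. Brock and A. Yu. Solynin, \emph{An approach to symmetrization via polarization}, Trans. Amer. Math. Soc. \textbf{352} (2000).

\bibitem{BuS} A. Burchard and M. Schmuckenschl\"ager, \emph{Comparison theorems for exit times}, Geom. Funct. Anal. \textbf{11} (2001).

\bibitem{CL} E. A. Carlen and M. Loss, \emph{Extremals of functionals with competing symmetries}, J. Funct. Anal. \textbf{88} (1990).

\bibitem{Ch} M. Christ, \emph{A sharpened Riesz--Sobolev inequality}, arXiv:1706.02007.

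\bibitem{Cw} M. Cwikel, \emph{Weak type estimates for singular values and the number of bound states of Schr\"odinger operators}, Ann. of Math. \textbf{106} (1977).

\bibitem{dCW} M. P. do Carmo and N. R. Wallach, \emph{Minimal immersions of spheres into spheres}, Ann. of Math. \textbf{93} (1971).

\bibitem{DEFFL} J. Dolbeault, M. J. Esteban, A. Figalli, R. L. Frank and M. Loss, \emph{Sharp stability for Sobolev and log-Sobolev inequalities, with optimal dimensional dependence}, Camb. J. Math. \textbf{13} (2025).

\bibitem{Du} J. Duoandikoetxea, \emph{Reverse H\"older inequalities for spherical harmonics}, Proc. Amer. Math. Soc. \textbf{101} (1987).

\bibitem{F} R. L. Frank, \emph{The Lieb--Thirring inequalities: recent results and open problems}, arXiv:2007.09326.

\bibitem{FGL} R. L. Frank, D. Gontier and M. Lewin, \emph{Optimizers for the finite-rank Lieb--Thirring inequality}, arXiv:2109.05984.

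\bibitem{GGM} V. Glaser, H. Grosse and A. Martin, \emph{Bounds on the number of eigenvalues of the Schr\"odinger operator}, Comm. Math. Phys. \textbf{59} (1978).

\bibitem{HPP1} E. Humbert, R. P\'etrides and B. Premoselli, \emph{Extremising eigenvalues of the GJMS operators in a fixed conformal class}, arXiv:2505.08280.

\bibitem{HPP2} E. Humbert, R. P\'etrides and B. Premoselli, \emph{A Weyl law for conformal eigenvalues and Cwikel--Lieb--Rozenblum inequalities on manifolds}, arXiv:2612.12858.

\bibitem{KNPP} M. Karpukhin, N. Nadirashvili, A. V. Penskoi and I. Polterovich, \emph{An isoperimetric inequality for Laplace eigenvalues on the sphere}, J. Differential Geom. \textbf{118} (2021).

\bibitem{LP} J. M. Lee and T. H. Parker, \emph{The Yamabe problem}, Bull. Amer. Math. Soc. \textbf{17} (1987).

\bibitem{LL} E. H. Lieb and M. Loss, \emph{Analysis}, 2nd ed., American Mathematical Society, 2001.

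\bibitem{Ma} P. Martynyuk, \emph{Conformally critical metrics and optimal bounds for Dirac eigenvalues on spin surfaces}, arXiv:2604.14840.

\bibitem{Mo} C. Morpurgo, \emph{Sharp inequalities for functional integrals and traces of conformally invariant operators}, Duke Math. J. \textbf{114} (2002).

\bibitem{PV} B. Premoselli and J. V\'etois, \emph{Nonexistence of minimizers for the second conformal eigenvalue near the round sphere in low dimensions}, J. Differential Geom., to appear, arXiv:2408.07823.

\bibitem{Sc} R. Schoen, \emph{Conformal deformation of a Riemannian metric to constant scalar curvature}, J. Differential Geom. \textbf{20} (1984).

\end{thebibliography}

\end{document}
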